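# The coarsening law for the condensing zero-range process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the symmetric condensing zero-range process, started from a homogeneous state of supercritical density. We prove that at time $t$ the excess mass sits in clusters of size $t^{1/3}$ in dimension one and $t^{1/2}$ in higher dimensions, up to powers of $\log t$. These exponents were predicted in the physics literature in 2003–2005. The result holds for every tail exponent $b>2$ and every supercritical density, on tori and on $\mathbb Z^d$. We also determine, up to logarithms, the time needed to reach the single-condensate state of Armendáriz and Loulakis in total variation.

## 1. Introduction

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ and $V=L^d$. The symmetric zero-range process on $\mathbb N_0^\Lambda$ has generator
$$\mathcal LF(\eta)=\sum_x\sum_{y\sim x}g(\eta_x)\,[F(\eta-\delta_x+\delta_y)-F(\eta)].$$
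We assume that $g(0)=0$ and that, for some $b>2$ and all $j\ge1$,
$$g(j)>0,\qquad |g(j)-1|\le C/j,\qquad g(1)\cdots g(j)\asymp j^b .$$
The standard example is Evans' model $g(j)=1+b/j$. The critical law $\nu(j)\propto 1/(g(1)\cdots g(j))$ has finite mean $\rho_c$, and the product measure $\nu^\Lambda$ is reversible.

### Previous work

In equilibrium at a density $\rho>\rho_c$, the excess mass occupies one site [JMP, GSS]. Armendáriz and Loulakis [AL] proved that the remaining sites are close in total variation to independent samples from $\nu$.

How this state forms was studied by heuristics and simulation by Godrèche [G] and by Großkinsky, Schütz and Spohn [GSS]; see also [EH]. The prediction is that the excess mass collects in clusters whose size grows like $t^{1/3}$ for $d=1$, like $(t/\log t)^{1/2}$ for $d=2$, and like $t^{1/2}$ for $d\ge3$.

The rigorous results concern other regimes.

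* On a fixed finite graph with a diverging number of particles, the formation of the condensate is described in [ABCJ, BJL, BCL], and its later motion in [BL].
* In the thermodynamic limit, [AGL] describes the motion of an existing condensate for $d=1$ and large $b$. The formation time $L^3$ appears there as a heuristic.
* The hydrodynamic limit is known for subcritical profiles [Sta], with partial results beyond them [LS].
* On the complete graph, the mean-field equation and its long-time limit are treated in [GJ, Sch].

To my knowledge, neither the upper nor the lower bound in the coarsening law was known in any dimension.

### Results

Put
$$z=3\quad\text{if } d=1,\qquad z=2\quad\text{if } d\ge2 .$$
We call the initial law *homogeneous with density* $\rho$ if
$$E\Big(\sum_x f_x(\eta_x(0)-\rho)\Big)^2\le C_0\sum_xf_x^2\qquad\text{for all } f:\Lambda\to\mathbb R. \tag{H}$$
Examples are i.i.d. occupation numbers with mean $\rho$ and finite variance, and $\lfloor\rho V\rfloor$ particles placed independently and uniformly.

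Let $q_t$ be the law of $\eta(t)$ and let $H(t)$ be its relative entropy with respect to $\nu^\Lambda$. For $J\subset\mathbb R$, let
$$\mathsf m(J)=\frac1V\sum_x\eta_x1\{\eta_x\in J\}$$
be the mass per site carried by occupation numbers in $J$.

**Theorem 1 (coarsening law).** *Let $d\ge1$, $b>2$, $\rho>\rho_c$, and assume* (H). *There are $C,t_0$, depending only on $d,g,\rho,C_0$, such that the following holds with $m_\pm=t^{1/z}(\log t)^{\pm C}$.*

(a) *For $t_0\le t\le V^z$,*
$$m_-\le\frac1V\sum_xE\,\eta_x(t)^2\le m_+,\qquad H(t)\le \frac V{m_-}.$$

(b) *As $t\to\infty$, uniformly over $L$ with $V^z\ge t$, the configuration $\eta(t)$ satisfies, in $L^1$,*
$$\mathsf m[0,m_-)\to\rho_c,\qquad \mathsf m[m_-,m_+]\to\rho-\rho_c,\qquad \mathsf m(m_+,\infty)\to0,$$
*and $\mathsf m\{j\}\to j\nu(j)$ for each fixed $j$.*

(c) *On $\mathbb Z^d$, with i.i.d. initial data of mean $\rho$ and finite variance, $m_-\le E\eta_0(t)^2\le m_+$ for all $t\ge t_0$, and $E[\eta_0(t);\,m_-\le\eta_0(t)\le m_+]\to\rho-\rho_c$.*

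Let $\nu^{N,x}$ be the law on $\mathbb Z^\Lambda$ under which the $\eta_y$, $y\ne x$, are i.i.d. with law $\nu$ and $\eta_x=N-\sum_{y\neq x}\eta_y$. The theorem of [AL] says that the stationary law with $N$ particles is close to $V^{-1}\sum_x\nu^{N,x}$.

**Theorem 2 (condensation time).** *Let $L\to\infty$ and $N/V\to\rho>\rho_c$. There is $C$ such that:*

(a) *Uniformly over all initial laws with $N$ particles and all $\tau\ge V^z(\log V)^C$,*
$$\min_\alpha\Big\|q_\tau-\sum_x\alpha_x\nu^{N,x}\Big\|_{TV}\to0,$$
*where $\alpha$ ranges over probability vectors on $\Lambda$.*

(b) *Under* (H), *if $\tau\le V^z(\log V)^{-C}$, then $\max_x\eta_x(\tau)/V\to0$ in probability.*

For a translation invariant initial law, averaging over translations makes $\alpha$ uniform. Hence uniformly placed particles reach equilibrium in total variation at time $L^3$ for $d=1$ and $L^{2d}$ for $d\ge2$, up to logarithms.

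The powers of the logarithm are not optimized, and the predicted logarithmic correction in $d=2$ is not resolved. Asymmetric jumps are not treated.

### Method

A state with clusters of size $m$ has relative entropy about $V/m$. We prove that $H(t)$ decays like $Vt^{-1/z}$, up to logarithms. This forces the clusters to be large. It also forces them to be small, because dissipation controls displacement in $H^{-1}$, as in the work of Kohn and Otto [KO].

The main new tool is Proposition 5. We hide the occupation numbers of a sparse, size-biased random set of sites. The hidden sites act as reservoirs for the others. This defines a local fugacity for an arbitrary law, and the entropy is bounded by the distance of this fugacity from $1$. The fugacity can stay away from $1$ in regions without excess mass. A localized $H^{-1}$ estimate shows that large regions of this kind are rare.

Other ideas we borrow are the one-block estimate [GPV], Stein's method for concentration [Ch], the particle-removal form of the Dirichlet form [HS], the microscopic use of the $H^{-1}$ norm [CY], and the combination of energy, dissipation and distance in [OW].

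## 2. Preliminaries

Constants $C,c$ depend only on $d,g,\rho,C_0$ and may change from line to line. Put $\gamma=\rho-\rho_c$ and $g_*=\max(4,\sup g)$. We often use
$$g(j+1)\nu(j+1)=\nu(j),\qquad\nu(j)\asymp(1+j)^{-b}.$$
Norms on $\Lambda$ refer to counting measure. For $Q\subset\Lambda$, let $\operatorname{osc}_Qf=\max_Qf-\min_Qf$, and let $\mathcal E_Q(f)$ be the sum of $(f_x-f_y)^2$ over the edges inside $Q$. Write $\mathcal E(f)=\mathcal E_\Lambda(f)=\langle f,-\Delta f\rangle$.

### Dissipation

For a law $q$ with density $h=q/\nu^\Lambda$, put $H=E\log h$ and
$$a_x(\xi)=g(\xi_x+1)\,q(\xi+\delta_x)=\nu^\Lambda(\xi)\,h(\xi+\delta_x),$$
$$D_Q=\sum_\xi\mathcal E_Q\big(\sqrt{a(\xi)}\big),\qquad D=D_\Lambda .$$
A change of variables gives
$$\sum_\xi a_x(\xi)F(\xi)=E[g(\eta_x)F(\eta-\delta_x)], \tag{1}$$
$$E\,\mathcal LF=-\sum_\xi\sum_{\text{edges }xy}(a_x-a_y)(\xi)\,[F(\xi+\delta_x)-F(\xi+\delta_y)]. \tag{2}$$
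Let $D(s)$ be the value of $D$ for $q_s$. Taking $F=\log h$ gives the usual entropy inequality
$$H(s')+4\int_s^{s'}D\le H(s)\le H(0)\le CV\qquad(s\le s'). \tag{3}$$
The last bound holds because $H\le E\sum_x\log(1/\nu(\eta_x))$ and $E\sum_x\eta_x\le CV$. If the particle number is random, such computations are done on each finite state space with a fixed particle number and then summed.

### Scales

Fix a large $t$, put $\lambda=\log t$, and fix $m$ with
$$t^{1/4}\le m\le t^{1/z},\qquad m<V.$$
We write $X\lesssim Y$ for $X\le\lambda^CY$. All estimates hold for large $t$, with constants and thresholds independent of $m$ and $L$. Note that $e^{-c\lambda^2}$ is smaller than any power of $1/t$.

Let $K_0$ be the least power of two exceeding $\lambda^{2+5/(b-2)}$, and set
$$\Gamma=K_0^{b+2},\qquad I=\lceil\Gamma^{2d+2}\rceil,\qquad k=I^{16b+52}.$$
These four numbers are $\lesssim1$. Errors will be measured by
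$$\mathcal D=V/m+m^zD .$$

### Cells

Cut $[0,L)$ at the points $\lfloor jL2^{-i}\rfloor$. The nonempty products of the resulting integer intervals are the *cells* of generation $i$. We stop when all cells are singletons. The parent of a cell $Q$ is denoted by $\hat Q$.

The *boxes* are the cells of the last generation in which all cells have more than $m$ sites. The *blocks* are defined in the same way with $k$ in place of $m$. Thus boxes have at most $Cm$ sites, blocks have at most $Ck$ sites, and each box is a union of blocks. There are $O(\lambda)$ generations below the boxes.

For a cell with $|Q|\le Cm$,
$$m^2(\operatorname{osc}_Qf)^2\le C\lambda^2m^z\,\mathcal E_Q(f). \tag{4}$$
Indeed, by the Poincaré inequality, the averages of $f$ over a cell $Q'\subset Q$ and over one of its children differ by at most $C(|Q'|^{2/d-1}\mathcal E_Q(f))^{1/2}$. Now use $|Q'|^{2/d-1}\le Cm^{z-2}$ and sum over generations.

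On blocks $S$ we only need $(\operatorname{osc}_Sf)^2\le|S|\,\mathcal E_S(f)$. Finally, for $a\ge0$ and $\theta\ge1$,
$$\operatorname{osc}a\le\theta^{-1}\min a+2\theta(\operatorname{osc}\sqrt a)^2 . \tag{5}$$

## 3. Two local estimates

In this section and the next, $q$ is an arbitrary law.

### A one-block estimate

For a block $S$, let $p_j$ be the fraction of its sites with $\eta_x=j$. A bar denotes an average over $S$. Call $S$ *regular* if
$$|g(j+1)p_{j+1}-\bar g\,p_j|\le I^{-12}\nu(j)\qquad\text{for all } j<I^4 .$$
We will also need the bounded function
$$\Theta(j)=g(j)-(j-\rho)(g(j)-1).$$

**Lemma 3.** (a) *The expected number of sites in irregular blocks is $\lesssim V/m+mD$.*

(b) *In a regular block,*
$$\sum_{j\le I}jp_j\le\rho_c+C/I,\qquad \bar\Theta+\gamma(\bar g-1)^2\le C(1+\bar\eta)/I .$$

*Proof.* (a) Fix $S$, an index $j<I^4$ and a sign. Put
$$Y=\pm(g(j+1)p_{j+1}-\bar gp_j),\qquad\epsilon=k^{-1/4},\qquad F=\min(1,e^{\sqrt k(Y-\epsilon)}).$$
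Removing a particle changes $Y$ by $O(1/k)$, so it multiplies $F$ by $1+O(k^{-1/2})$. By (1),
$$\pm\frac1{|S|^2}\sum_{x,y\in S}\sum_\xi(a_x-a_y)(\xi)\,1\{\xi_x=j\}F(\xi)=E[YF]+O(k^{-1/2})\,EF .$$
By (5) with $\theta=m$, the left side is at most $g_*/m+2m|S|D_S$. Therefore
$$\tfrac\epsilon2P(Y\ge\epsilon)-Ce^{-k^{1/4}/2}\le E[(Y-\tfrac\epsilon2)F]\le g_*/m+2m|S|D_S .$$
Since $\epsilon\le I^{-12}\nu(j)$, summing over $j$, signs and blocks proves (a).

(b) Put $h_j=p_j/\nu(j)$, so that $|h_{j+1}-\bar gh_j|\le I^{-12}$ for $j<I^4$.

We first show that $\bar g\le1+I^{-2}$. Suppose not. Iterating backwards from $h_{I^4}\le CI^{4b}$ gives
$$h_j\le CI^{4b}e^{-I^2/4}+I^{-8}\le2I^{-8}\qquad(j\le I^4/2).$$
Then all but a fraction $2I^{-8}$ of the sites hold more than $I^4/2$ particles. Hence $\bar g\le1+CI^{-4}$, a contradiction.

Let $\phi=\min(\bar g,1)$, and let $\nu_\phi(j)\propto\phi^j\nu(j)$, a law with mean $R\le\rho_c$. Iterating forwards from $h_0\le C$ gives $|h_j-h_0\phi^j|\le C/I$ for $j\le I$. Thus, for some $0\le\alpha\le C$,
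$$|p_j-\alpha\nu_\phi(j)|\le C\nu(j)/I\qquad(j\le I).$$
Summing over $j\le I$ and using Markov's inequality gives
$$1-C(1+\bar\eta)/I\le\alpha\le1+C/I.$$
The first claim follows, and so does $\|p-\nu_\phi\|_1\le C(1+\bar\eta)/I$.

Under $\nu_\phi$, the means of $g(j)$ and $jg(j)$ are $\phi$ and $\phi(R+1)$. Hence
$$\nu_\phi(\Theta)=-(\rho-R)(1-\phi)\le-\gamma(1-\phi).$$
Since $(\bar g-1)^2\le1-\phi+I^{-4}$, the second claim follows. ∎

### Coexisting clusters dissipate entropy

Put
$$\omega(Q)=\sum_{x\in Q}(1+\eta_x),\qquad n_K(Q)=\#\{x\in Q:\eta_x\ge K\}.$$

**Lemma 4.** *Let $Q\subset\Lambda$ and $K\geq1$. Let $\mathcal A\subset\{\omega(Q)\le M\}$ be an event determined by $\omega(Q)$ and the configuration outside $Q$. Let $\mathcal A^-=\{\xi:\xi+\delta_x\in\mathcal A\}$, which does not depend on $x\in Q$. Put*
$$n=(n_K(Q)-1)_+,\qquad n_0=C_1MK^{1-b},\qquad\Xi=M\sum_{\xi\in\mathcal A^-}\operatorname{osc}_Qa(\xi).$$
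*For a suitable constant $C_1$,*
$$E[n;\mathcal A]\le n_0+C\Xi,\qquad E[n;\,\mathcal A\cap\{n\ge4n_0\}]\le P(\mathcal A)+C\Xi .$$

*Proof.* We show that for every $F:\mathbb N_0\to[0,1]$,
$$E[nF(n);\mathcal A]\le n_0E[F(n+1);\mathcal A]+C\Xi . \tag{6}$$
Let $X(\eta)$ be the first site of $Q$, in a fixed order, with maximal occupation. Then $n$ counts the sites $y\in Q\setminus\{X\}$ with $\eta_y\ge K$.

Given $\eta\in\mathcal A$ and such a $y$, move all $j=\eta_y$ particles from $y$ to $x=X(\eta)$, and call the result $\beta$. Then
$$\beta\in\mathcal A,\qquad X(\beta)=x,\qquad \beta_y=0,\qquad K\le j\le\beta_x/2,\qquad n(\eta)=n(\beta)+1.$$
Put $\beta^i=\beta-i\delta_x+i\delta_y$ and $\xi^i=\beta^i-\delta_x$. Thus $\eta=\beta^j$, and
$$h(\beta^j)\le h(\beta)+\sum_{i<j}\frac{\operatorname{osc}_Qa(\xi^i)}{\nu^\Lambda(\xi^i)} .$$
For $i<j\le\beta_x/2$,
$$\nu^\Lambda(\beta^j)\asymp j^{-b}\nu^\Lambda(\beta),\qquad\nu^\Lambda(\xi^i)\asymp(1+i)^{-b}\nu^\Lambda(\beta).$$
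Fix $(\beta,y)$ and sum over the values of $j$ that arise in this way. This gives
$$\sum_jq(\beta^j)\le C_1K^{1-b}q(\beta)+C\sum_i(1+\xi^i_y)\operatorname{osc}_Qa(\xi^i),$$
where $i$ ranges below the largest such $j$. For these $i$ we have $\xi^i\in\mathcal A^-$ and $X(\xi^i)=x$, so the pair $(\xi^i,y)$ determines $\beta$ and $i$. Multiply by $F(n(\beta)+1)$ and sum over $(\beta,y)$. Since $|Q|\le\sum_{y\in Q}(1+\xi_y)\le M$ on $\mathcal A^-$, we obtain (6).

The choice $F=1$ gives the first claim. For the second, take $F(j)=\min(1,(j/(2n_0)-1)_+)$. Then
$$n_0F(j+1)\le n_0F(j)+\tfrac12\le\tfrac12jF(j)+\tfrac12,$$
and $F=1$ on $[4n_0,\infty)$. ∎

## 4. The fugacity field

**Proposition 5.** *Suppose that $E\sum_x\eta_x\le CV$ and $E\sum_x\eta_x^2\le CVt$ under $q$. One can couple $\eta\sim q$ with a random function $u:\Lambda\to[0,C]$ and random variables $W_B\ge0$, indexed by boxes, such that:*

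(i) $E\,\mathcal E(u)\le D$ *and* $E\sum_BW_B\lesssim\mathcal D$;

(ii) *for every box $B$,*
$$\sum_{x\in B}\eta_xu_x\le(\rho_c+\lambda^{-1})\sum_{x\in B}u_x+W_B;$$

(iii) $H\le\Gamma E\|u\|_2^2+C\lambda^{-1}E\|u\|_1+\lambda^C\mathcal D$.

The field $u$ measures the distance of the local fugacity from $1$. Part (ii) says that the $u$-weighted density is essentially at most critical.

*Proof.* **Step 1: construction.** Let $m_0$ be the largest power of two not exceeding $m\lambda^{-6}$. Let $\mathcal K=\{1,K_0,2K_0,4K_0,\dots,m_0\}$. For $K\in\mathcal K$ put $c_K=K/\sum_{K'\in\mathcal K}K'$, so that $K/(2m_0)\le c_K\le K/m_0$. Define
$$\kappa_1(j)=c_1,\qquad\kappa_K(j)=c_Ke^{-\lambda^2(1-j/K)_+}\quad(K\ge K_0),\qquad\kappa=\sum_{K\in\mathcal K}\kappa_K .$$
Then
$$\kappa(j)\le C(1+j)/m_0,\qquad\kappa(j)\le\tfrac34\ \text{ for } j\le m_0/2,\qquad\kappa(j)=1\ \text{ for } j\ge m_0. \tag{7}$$

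Given $\eta$, define $\zeta$ independently at each site. With probability $\kappa_K(\eta_x)$, set $\zeta_x=*_K$ and say that $x$ is *marked with label $K$*. With the remaining probability $1-\kappa(\eta_x)$, set $\zeta_x=\eta_x$. Let $T(\eta,\zeta)$ be this product kernel, and put
$$\tilde q(\zeta)=\sum_\eta q(\eta)T(\eta,\zeta),\qquad A_x(\zeta)=\sum_\xi a_x(\xi)T(\xi,\zeta).$$
Define two functions of $\zeta$:
$$u_x=\Big|\sqrt{\min(A_x/\tilde q,\,g_*)}-1\Big|,\qquad U_x=\big(\sqrt{A_x}-\sqrt{g_*\tilde q}\,\big)_+ ,$$
with $u=0$ where $\tilde q=0$. Considering the cases $U_x=0$ and $U_x>0$ separately gives
$$(\sqrt{A_x}-\sqrt{\tilde q})^2\le2\tilde qu_x^2+2U_x^2,\qquad|A_x-\tilde q|\le C\tilde qu_x+2U_x^2 . \tag{8}$$
Markov kernels contract the Hellinger distance, so $\sum_\zeta\mathcal E(\sqrt{A(\zeta)})\le D$. Consequently
$$E\,\mathcal E(u)\le D,\qquad\sum_\zeta\mathcal E(U(\zeta))\le D.$$

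**Step 2: marked sites.** Fix $x$ and a value $\zeta'$ of $\zeta$ off $x$. Put $\mu_j=P(\eta_x=j,\ \zeta_{\Lambda\setminus x}=\zeta')$ and $|\mu|=\sum_j\mu_j$. Then
$$\tilde q(*_K,\zeta')=\sum_j\mu_j\kappa_K(j),\qquad A_x(*_K,\zeta')=\sum_{j\ge1}\mu_j\,g(j)\kappa_K(j-1).$$
Since $\kappa_K$ is nondecreasing, $U_x=0$ whenever $x$ is marked.

Let $K\ge K_0$. The difference $|g(j)\kappa_K(j-1)-\kappa_K(j)|$ is at most $C\lambda^2\kappa_K(j)/K$ if $j\ge K/2$, and at most $Ce^{-\lambda^2/2}$ otherwise. We also have $\tilde qu_x\le|A_x-\tilde q|$. Hence there are random variables $\varepsilon_x\in[0,C]$ such that
$$u_x\le C\lambda^2/K+\varepsilon_x\ \text{ on }\{\zeta_x=*_K\},\qquad E\varepsilon_x\le e^{-c\lambda^2}. \tag{9}$$
For $K=1$ this is trivial.

If a box $B$ contains a marked site, then $U$ vanishes there, and (4) gives $m\sum_{x\in B}U_x^2\lesssim m^z\mathcal E_B(U)$. The total $A_x$-mass of those $\zeta$ with no marked site in $B$ is at most $g_*(1-c_1)^m\le e^{-c\lambda^2}$. Since $U_x^2\le A_x$, we conclude that
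$$m\sum_\zeta\|U(\zeta)\|_2^2\lesssim\mathcal D. \tag{10}$$

**Step 3: entropy.** Let $\tilde\nu$ be the law of $\zeta_x$ when $\eta_x\sim\nu$. Under this reference law, the conditional probability of $\eta_x=j$ given $\zeta_x=*_K$ is at least $\nu(j)e^{-\lambda^2}$. The chain rule for entropy and (7) give
$$H-H(\tilde q\,|\,\tilde\nu^\Lambda)\le E\sum_x\kappa(\eta_x)\big(\lambda^2+C\log(2+\eta_x)\big)\lesssim V/m .$$
By tensorization of entropy [BLM, Ch. 4], in the notation of Step 2,
$$H(\tilde q\,|\,\tilde\nu^\Lambda)\le\sum_x\sum_{\zeta'}|\mu|\;H\big(P(\zeta_x\in\cdot\mid\zeta')\,\big|\,\tilde\nu\big).$$

Every possible value of $\zeta_x$ has $\tilde\nu$-probability at least $t^{-C}$; here we use that $1-\kappa(j)\ge c/m_0$ for $j<m_0$. Also,
$$s\log s-s+1\le C(1+\log_+s)(\sqrt s-1)^2.$$
So each one-site entropy is at most $C\lambda$ times the squared Hellinger distance. Put $f_j=\sqrt{\mu_j/\nu(j)}$. By Hellinger contraction, the $(x,\zeta')$ term is at most
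$$C\lambda\sum_j\nu(j)\big(f_j-\sqrt{|\mu|}\big)^2\le4C\lambda\sum_j\nu(j)(f_j-f_0)^2 ,$$
where we used that $\sqrt{|\mu|}=\|f\|_{L^2(\nu)}$.

In the last sum, the terms $j>m_0/2$ contribute at most $2\sum_{j>m_0/2}\mu_j+C|\mu|/m_0$. Summed over $(x,\zeta')$, this is $\lesssim V/m$.

For $j\le m_0/2$ we use
$$(f_j-f_0)^2\le2K_0\sum_{i<K_0}(f_{i+1}-f_i)^2+2\sum_{K_0\le i<j}|f_{i+1}^2-f_i^2| .$$
These terms therefore contribute at most
$$CK_0^{b+1}\sum_{i<K_0}\nu(i)(f_{i+1}-f_i)^2+C\sum_{K_0\le i<m_0/2}i\,\nu(i)\,|f_{i+1}^2-f_i^2| .$$
For these $i$ we have $1-\kappa(i)\ge1/4$ and
$$\tilde q(i,\zeta')=(1-\kappa(i))\,\nu(i)f_i^2,\qquad A_x(i,\zeta')=(1-\kappa(i))\,\nu(i)f_{i+1}^2 .$$
Apply (8) and (10), and note that $C\lambda K_0^{b+1}\le\Gamma$. The result is
$$H\le\Gamma E\|u\|_2^2+C\lambda\,E\sum_x\eta_xu_x1\{\eta_x\ge K_0\}+\lambda^C\mathcal D. \tag{11}$$

**Step 4: clusters.** Call a family of nonnegative random variables an *error* if the expectation of its sum is $\lesssim\mathcal D$. We claim that, for some error $(W'_B)$,
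$$\sum_{x\in B}\eta_xu_x1\{\eta_x\ge K_0\}\le C\lambda^{-2}\sum_{x\in B}(1+\eta_x)u_x+W'_B . \tag{12}$$

A site with $\eta_x\ge m_0$ is always marked, and it has label $K$ with conditional probability $c_K$. By (9), the expected total contribution of such sites is at most
$$C\lambda^3V/m_0+E\sum_x\eta_x\varepsilon_x.$$
This is $\lesssim V/m$, by Cauchy–Schwarz and the second moment assumption.

Call a cell $Q$ in a generation below the boxes *light* if $\omega(Q)\le m<\omega(\hat Q)$. Every box has $\omega(B)>m$. So the light cells are disjoint and cover all sites with $\eta_x<m_0$.

A given site lies in $\hat Q$ for at most $C\lambda$ light cells $Q$. Hence there are at most $C\lambda\,\omega(\Lambda)/m$ light cells. By (4),
$$m\operatorname{osc}_{\hat Q}u\le1+C\lambda^2m^z\mathcal E_{\hat Q}(u).$$
It follows that the family $(m\operatorname{osc}_{\hat Q}u)_{Q\text{ light}}$ is an error.

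Fix a light cell $Q$ and a power of two $K\in[K_0,m_0/2]$; there are $O(\lambda)$ such $K$. The sites of $Q$ with $K\le\eta_x<2K$ contribute at most $2Kn_K(Q)\max_Qu$, and $Kn_K(Q)\le m$. There are two cases.

*Case 1: $Kn_K(Q)<\lambda^{-4}m$.* Since $\omega(\hat Q)>m$, the contribution is at most
$$2\lambda^{-4}\sum_{x\in\hat Q}(1+\eta_x)u_x+2m\operatorname{osc}_{\hat Q}u .$$
Summed over $Q\subset B$ and $K$, this has the form of the right side of (12).

*Case 2: $Kn_K(Q)\ge\lambda^{-4}m$.* Given $\eta$, the probability that no site of $Q$ has label $K$ is at most $\exp(-c_Kn_K(Q))\le e^{-\lambda^2/2}$. On that event the contribution is at most $Cm$, which yields an error. On the complementary event, (9) bounds the contribution by
$$C\lambda^2n_K(Q)+2m\sum_{x\in Q}\varepsilon_x+2m\operatorname{osc}_Qu .$$
The last two terms are errors.

For the first term, apply Lemma 4 to a fixed cell $Q$, with $\mathcal A=\{Q\text{ is light}\}$ and $M=m$. In Case 2 we have $n_K(Q)\ge2$. Since $K^{b-2}\ge\lambda^5$,
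$$n\ge\tfrac12n_K(Q)\ge\frac{m}{2\lambda^4K}\ge4C_1mK^{1-b}=4n_0.$$
By (1), (4) and (5) with $\theta=m$, we have $\Xi\le g_*P(\mathcal A)+C\lambda^2m^zD_Q$. Hence
$$E[n_K(Q);\ Q\text{ light, Case 2}]\le CP(Q\text{ light})+C\lambda^2m^zD_Q .$$
The sum of this over $Q$ and $K$ is $\lesssim\mathcal D$. This proves (12).

**Step 5: conclusion.** By Lemma 3(b), each block $S$ satisfies
$$\sum_{x\in S}\eta_xu_x1\{\eta_x<K_0\}\le\Big(\rho_c+\frac CI\Big)\sum_{x\in S}u_x+C|S|\operatorname{osc}_Su+CK_0|S|\,1\{S\text{ irregular}\}.$$
The last two terms are errors, by Lemma 3(a) and the bound $\operatorname{osc}_Su\le1/m+m|S|\mathcal E_S(u)$.

Sum over $S\subset B$, add (12), and absorb the term $C\lambda^{-2}\sum_B\eta_xu_x$ on the left. This gives (ii) with an error $(W_B)$, and so completes (i). Substituting (ii) into (12), and then (12) into (11), gives (iii). ∎

## 5. Estimates in $H^{-1}$

We return to the process. Assume (H) and $t\le V^z$. Put
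$$r=\sqrt t,\qquad G=(t^{-1}-\Delta)^{-1},\qquad\|f\|_*^2=\langle f,Gf\rangle,\qquad\sigma=\eta-\rho,\qquad\mathcal N=\|\sigma\|_*^2.$$
By Cauchy–Schwarz,
$$\langle f,f'\rangle^2\le\|f\|_*^2\,\big(\mathcal E(f')+\|f'\|_2^2/t\big). \tag{13}$$

The heat kernel $e^{s\Delta}$ on the torus has diagonal entries at most $C(s^{-1/2}+1/V)$. Its second differences have $\ell^1$ norm at most $C/(1+s)$. Integrating these standard bounds against $e^{-s/t}\,ds$ gives
$$G(0,0)\le Ct^{1-1/z}\le Ct/m,\qquad\|\nabla^2Gf\|_1\le C\lambda\|f\|_1 . \tag{14}$$
Moreover,
$$G(x,y)\le G(0,0),\qquad\sum_{y\sim x}\big(G(0,0)-G(x,y)\big)=1-G(0,0)/t\le1. \tag{15}$$

**Lemma 6.** *For $s\le t$,*
$$E\mathcal N(\eta(s))\le CVt^{1-1/z}+C\Big(\int_0^t\sqrt D\Big)^2 .$$
*In particular, $E\sum_x\eta_x(s)^2\le CVt$, so Proposition 5 applies to $q_s$.*

*Proof.* By (H), $E\mathcal N(\eta(0))\le C_0VG(0,0)$. With $\psi=G(\xi-\rho)$, we have
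$$\mathcal N(\xi+\delta_x)-\mathcal N(\xi+\delta_y)=2(\psi_x-\psi_y).$$
By (2) and Cauchy–Schwarz, followed by (1) and (15),
$$\Big|\frac d{ds}E\mathcal N\Big|\le C\sqrt D\,\Big(\sum_\xi\sum_{\text{edges }xy}(a_x+a_y)(\psi_x-\psi_y)^2\Big)^{1/2}\le C\sqrt D\,\big(E\,\mathcal E(G\sigma)+V\big)^{1/2}.$$
Since $\mathcal E(G\sigma)\le\mathcal N$, integration gives the first claim. The second follows from (3) and $\|\sigma\|_2^2\le(4d+1)\mathcal N$. ∎

We next localize the norm. Let $w$ be the periodization of $\exp(-\sqrt{1+|x|^2/t})$, normalized so that $\|w\|_2=1$. It has the following elementary properties.

* Its differences of order $j\le3$ are bounded pointwise by $Cw/r^j$.
* $\|w\|_\infty^2\le C(r\wedge L)^{-d}\le C/m$ and $\|w\|_\infty\|w\|_1\le C$.
* $w^2\ge c(r\wedge L)^{-d}$ within distance $r$ of the origin.

Let $w^o$ be its translate centred at $o\in\Lambda$, and put $\mathcal N_o=\|w^o\sigma\|_*^2$. Note that $\sum_o(w^o_x)^2=1$. Call $o$ *bad* if $\mathcal N_o>C_2t/I$.

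**Lemma 7.** *For a suitable constant $C_2$ and every $s\le t$, the expected number of bad sites at time $s$ is $\lesssim V/m$.*

*Proof.* Fix $o$ and write $w=w^o$. Put $v=G(w\sigma)$, so that $\mathcal N_o=\mathcal E(v)+\|v\|_2^2/t$. A jump from $x$ to $y$ changes $\mathcal N_o$ by
$$2(w_yv_y-w_xv_x)+2w_xw_y\big(G(0,0)-G(x,y)\big)+(w_x-w_y)^2G(0,0). \tag{16}$$
Write $g$ and $\Theta$ also for the fields $g(\eta_x)$ and $\Theta(\eta_x)$. By (14) and (15),
$$\tfrac12\mathcal L\mathcal N_o\le\langle\Delta(wv),g-1\rangle+\langle w^2,g\rangle+C/m .$$
Since $\Delta v=v/t-w\sigma$, we have $\Delta(wv)=-w^2\sigma+\mathcal R$, where
$$\mathcal R_x=(w_x/t+\Delta w_x)v_x+\sum_{y\sim x}(w_y-w_x)(v_y-v_x).$$
Therefore
$$\tfrac12\mathcal L\mathcal N_o\le\langle w^2,\Theta\rangle+\langle\mathcal R,g-1\rangle+C/m,\qquad\|\mathcal R/w\|_2^2\le C\mathcal N_o/t. \tag{17}$$

In particular, $\mathcal L\mathcal N_o\le C+C\mathcal N_o/t$. By (H), $E\mathcal N_o(0)\le C_0G(0,0)\le Ct/m$. Hence $E\mathcal N_o(s)\le Ct$ for $s\le t$.

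We now improve the bound on the drift. Let $\Pi$ denote averaging over blocks. Then $\langle w^2,\Theta\rangle\le\langle w^2,\Pi\Theta\rangle+Ck/r$, and
$$\begin{aligned}\langle\mathcal R,g-1\rangle&=\langle\mathcal R,\Pi g-1\rangle+\langle\mathcal R-\Pi\mathcal R,g-1\rangle\\&\le\gamma\langle w^2,(\Pi g-1)^2\rangle+C\mathcal N_o/t+Ck\|\nabla\mathcal R\|_1 .\end{aligned}$$
By the bounds on $w$ and (14),
$$\begin{aligned}\|\nabla\mathcal R\|_1&\le Cr^{-3}\|v\|_2+Cr^{-2}\mathcal E(v)^{1/2}+Cr^{-1}\|w\|_\infty\|\nabla^2v\|_1\\&\le C\sqrt{\mathcal N_o}/t+C\lambda r^{-1}\|w\|_\infty\|w\sigma\|_1 .\end{aligned}$$
On regular blocks, Lemma 3(b) bounds $\Pi\Theta+\gamma(\Pi g-1)^2$ by $C(1+\Pi\eta)/I$. On the other blocks this quantity is at most $C$. By (13),
$$\langle w^2,\Pi\eta\rangle\le2\langle w^2,\eta\rangle=2\rho+2\langle w\sigma,w\rangle\le C+C\sqrt{\mathcal N_o/t}.$$
Inserting these bounds in (17) gives
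$$\mathcal L\mathcal N_o\le C\mathcal N_o/t+C/I+CY_o,$$
where
$$Y_o=\sum_xw_x^2\,1\{x\text{ is in an irregular block}\}+k\lambda r^{-1}\|w\|_\infty\|w\sigma\|_1 .$$
By Lemma 3(a), (3) and $m\le r$,
$$\sum_oE\int_0^tY_o\lesssim Vt/m+mV\lesssim Vt/m .$$

Let $M_o$ be the Dynkin martingale of $\mathcal N_o$. By (16), its predictable quadratic variation grows at rate at most
$$C\mathcal E(wv)+C\sum_xw_x^4\le C(\mathcal N_o+1)/m.$$
Doob's inequality gives $E\sup_{s\le t}M_o(s)^2\le Ct^2/m$. By Gronwall's lemma,
$$\sup_{s\le t}\mathcal N_o(s)\le C\Big(\frac tI+\mathcal N_o(0)+\int_0^tY_o+\sup_{s\le t}|M_o(s)|\Big).$$
Take $C_2=4C$. If $o$ is bad, one of the last three terms exceeds $t/I$. Apply Markov's inequality to the first two and Chebyshev's inequality to the third, and sum over $o$. Since $I\lesssim1$, the lemma follows. ∎

## 6. Proof of Theorem 1

### An inequality between entropy, distance and dissipation

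Fix $s\le t$ and apply Proposition 5 to $q_s$. Write $W=\sum_BW_B$. We estimate the two norms of $u$ in (iii).

*The $\ell^1$ norm.* By (ii), (13) and $u\le C$,
$$\tfrac\gamma2\|u\|_1\le-\langle\sigma,u\rangle+W\le\sqrt{\mathcal N/t}\;\big(t\mathcal E(u)+C\|u\|_1\big)^{1/2}+W .$$
Hence
$$\|u\|_1\le C\big(\mathcal N/t+t\mathcal E(u)+W\big). \tag{18}$$

*The $\ell^2$ norm.* Put $\hat u_o=\sum_x(w^o_x)^2u_x$. A box has diameter at most $Crt^{-1/6}$, so $(w^o)^2$ varies on it by a factor $1+O(t^{-1/6})$. Multiply (ii) by $\max_B(w^o)^2$ and sum over $B$. This gives
$$\tfrac\gamma2\hat u_o\le-\langle w^o\sigma,w^ou\rangle+\sum_BW_B\max_B(w^o)^2 .$$
If $o$ is not bad, (13) bounds the square of the first term on the right by
$$C_2I^{-1}\big(t\mathcal E(w^ou)+\|w^ou\|_2^2\big).$$
We always have $\hat u_o\le C$. Summing over $o$ therefore yields
$$\|\hat u\|_2^2\le CI^{-1}\big(t\mathcal E(u)+\|u\|_2^2\big)+CW+C\,\#\{\text{bad sites}\}.$$

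Let $u'_o$ be the average of $u$ over the sites within distance $r/\Gamma$ of $o$. Then $\|u-u'\|_2^2\le C\Gamma^{-2}t\mathcal E(u)$. Since $u\geq0$, we also have $0\le u'\le C\Gamma^d\hat u$. As $\Gamma^{2d}/I\le\Gamma^{-2}$, we can absorb the term $\|u\|_2^2$ and obtain
$$\|u\|_2^2\le C\Gamma^{-2}t\mathcal E(u)+C\Gamma^{2d}\big(W+\#\{\text{bad sites}\}\big). \tag{19}$$

Insert (18) and (19) in (iii), and use (i), Lemma 7 and $\Gamma\ge\lambda$. We get
$$H(s)\le\frac C\lambda\Big(\frac{E\mathcal N(\eta(s))}t+tD(s)\Big)+\lambda^{C_3}\Big(\frac Vm+m^zD(s)\Big),$$
where $C_3$ does not depend on $m$. Put $A=C_3+1$ and choose $m=t^{1/z}\lambda^{-A}$, which is admissible for large $t$. Then, for all $s\le t$,
$$H(s)\le\frac C\lambda\Big(\frac{E\mathcal N(\eta(s))}t+tD(s)\Big)+Vt^{-1/z}\lambda^{2A}. \tag{20}$$

### Decay of the entropy

Let $\varphi(s)=s^{-1/z}\log^{2A}(s+3)$, and put
$$Z=\sup_{0<s\le V^z}\frac{H(s)}{V\varphi(s)}.$$
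This is finite by (3). We show that it is bounded independently of $L$.

Since $z\ge2$, we have $2^{-j}t\,\varphi(2^{-j}t)\le2^{-j/2}t\,\varphi(t)$. Using Cauchy–Schwarz and (3) on dyadic time intervals,
$$\int_0^t\sqrt D\le\sum_{j\ge1}\big(2^{-j}t\,H(2^{-j}t)\big)^{1/2}\le C\big(ZVt\varphi(t)\big)^{1/2}.$$
By Lemma 6,
$$E\mathcal N(\eta(s))\le C(1+Z)Vt\varphi(t)\qquad(s\le t). \tag{21}$$

Average (20) over $s\in[t/2,t]$. The entropy is nonincreasing, and $\int_{t/2}^tD\le H(t/2)\le2ZV\varphi(t)$. Thus
$$\frac{H(t)}{V\varphi(t)}\le\frac{C(1+Z)}{\log t}+1\le\frac Z2+2\qquad(t_0\le t\le V^z),$$
with $t_0$ independent of $Z$ and $L$. For $t\le t_0$, the left side is bounded by a constant, by (3). Hence $Z\le C$. Together with (21), this gives
$$H(t)\lesssim Vt^{-1/z},\qquad E\mathcal N(\eta(t))\lesssim Vt^{1-1/z}. \tag{22}$$

### Clusters are not too large

For $d\ge2$, (22) and $\|\sigma\|_2^2\le C\mathcal N$ give $E\sum_x\eta_x^2\lesssim Vt^{1/2}$.

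For $d=1$, let $\ell=\lfloor t^{1/3}\rfloor\le L$. Since $\eta\ge0$,
$$\sum_x\eta_x^2\le\frac1\ell\sum_x(\eta_{x+1}+\dots+\eta_{x+\ell})^2\le2\rho^2\ell V+C\mathcal N/\ell .$$
The last step uses Parseval's identity and the bound
$$\Big|\sum_{j=1}^\ell e^{ij\theta}\Big|^2\le\min\big(\ell^2,\sin^{-2}(\theta/2)\big)\le\frac C{t^{-1}+4\sin^2(\theta/2)}.$$
So in every dimension
$$\frac1VE\sum_x\eta_x(t)^2\lesssim t^{1/z}. \tag{23}$$

### Clusters are not too small

**Lemma 8.** *If $V\to\infty$, $K\to\infty$ and $KH/V\to0$ along a sequence of laws $q$, then $\mathsf m\{j\}\to j\nu(j)$ for each $j$, and $\mathsf m[0,K)\to\rho_c$, in $L^1$.*

*Proof.* Under $\nu^\Lambda$, a fixed deviation of the bounded variable $\mathsf m\{j\}$ from its mean has probability exponentially small in $V$. Since $H=o(V)$, the entropy inequality shows that its $q$-probability tends to $0$.

For fixed $J$, apply the entropy inequality to $\sum_xf(\eta_x)$, where $f(j)=(j/K)1\{J\le j<K\}\le1$. It gives
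$$E\,\mathsf m[J,K)\le KH/V+K\log\nu(e^f)\le KH/V+2\sum_{j\ge J}j\nu(j).$$
Pass to the limit and then let $J\to\infty$. ∎

Choose the exponent $C$ in $m_\pm$ large. Then (22) and Lemma 8 give the limits of $\mathsf m\{j\}$ and $\mathsf m[0,m_-)$, while (23) gives $E\,\mathsf m(m_+,\infty)\to0$. By (H), the total mass per site tends to $\rho$ in $L^1$. This proves (b).

Part (b) shows that the second moment is at least $\gamma m_-/2$ for large $t$. After enlarging $C$, this and (22)–(23) prove (a).

For (c), fix $t$ and let $L\to\infty$. The rates are bounded and the jumps have finite range. So the graphical construction shows that the law of $\eta_0(t)$ on the torus converges to its law on $\mathbb Z^d$. Also, $\eta_0(t)$ is at most $\eta_0(0)$ plus a Poisson variable of mean $2dg_*t$, so the squares are uniformly integrable. By translation invariance, (c) follows from (a) and (b). ∎

## 7. Proof of Theorem 2

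Part (b) follows from (23) and the bound $P(\max_x\eta_x\ge\epsilon V)\le(\epsilon V)^{-2}E\sum_x\eta_x^2$. For $\tau\le t_0$, use the Poisson bound above in place of (23).

For (a), we use Sections 2–4 with $t=V^z$ and $m=V/2$. Thus $\lambda=z\log V$.

**Step 1: the entropy becomes polylogarithmic.** Proposition 5 applies to every law with $N$ particles. For such a law,
$$\sum_x\eta_xu_x\ge\frac NV\|u\|_1-N\operatorname{osc}_\Lambda u.$$
By (4), $N\operatorname{osc}_\Lambda u\lesssim1+V^z\mathcal E(u)$. So (i) and (ii) give $E\|u\|_1\lesssim1+V^zD$. As $u$ is bounded, (iii) gives, for a new constant $A$,
$$H\le\lambda^A(1+V^zD).$$
Combine this with $H'\le-4D$ and $H(0)\le CV$. We obtain
$$H(s)\le2\lambda^A\qquad\text{for all } s\ge s_1:=\lambda^{A+1}V^z .$$

Let $\tau\ge\lambda^{2A+5}V^z$. By (3), there is $s\in[\tau,\tau+\lambda^{A+3}V^z]$ with $D(s)\le\lambda^{-3}V^{-z}$. By (4), and by (5) with $\theta=V\sqrt\lambda$, the law $q_s$ satisfies
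$$V^2\sum_\xi\big(\operatorname{osc}_\Lambda\sqrt{a(\xi)}\big)^2\le\frac C\lambda,\qquad V\sum_\xi\operatorname{osc}_\Lambda a(\xi)\le\frac C{\sqrt\lambda}. \tag{24}$$

**Step 2: $q_s$ is close to $q_\tau$.** We use Stein's theorem [St, Ch. III, Theorem 1]: for $1<p<\infty$, a reversible Markov semigroup $P_s$ extends holomorphically, as contractions on $L^p$, to the sector $|\arg s|<\frac\pi2(1-|2/p-1|)$. By Cauchy's estimate,
$$\|\partial_sP_s\|_{p\to p}\le\frac C{(p-1)s}\qquad(1<p\le2).$$

Let $h=q_{s_1}/\nu^\Lambda$, $\tilde h=h1\{\log h\le\lambda^{A+1}\}$ and $p=1+\lambda^{-A-1}$. With norms taken with respect to $\nu^\Lambda$,
$$\|h-\tilde h\|_1\le\frac{H(s_1)+1}{\lambda^{A+1}}\le\frac3\lambda,\qquad\|\tilde h\|_p\le e .$$
By reversibility, $q_s$ has density $P_{s-s_1}h$. Hence
$$\|q_s-q_\tau\|_{TV}\le\frac6\lambda+C\lambda^{A+1}\frac{s-\tau}{\tau-s_1}\le\frac C\lambda .$$
It therefore suffices to prove the claim for $q=q_s$.

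**Step 3: there is one condensate.** Let $K=V\lambda^{-A-1}$. Apply Lemma 4 with $Q=\Lambda$, $\mathcal A=\{\sum_x\eta_x=N\}$ and $M=N+V$. By (24) and $b>2$,
$$P(n_K(\Lambda)\ge2)\le CVK^{1-b}+C\lambda^{-1/2}\to0.$$
By Lemma 8, $\mathsf m[0,K)\to\rho_c$. So, with probability tending to one, exactly one site holds at least $K$ particles, and it holds $(\gamma+o(1))V$ of them.

**Step 4: the other sites are i.i.d.** Let $\chi$ be a nondecreasing Lipschitz function that vanishes on $(-\infty,\gamma/4]$ and equals $1$ on $[\gamma/2,\infty)$. For $x\in\Lambda$ and $\beta\in\mathbb N_0^{\Lambda\setminus x}$, let $\eta$ extend $\beta$ by $\eta_x=N-\sum_y\beta_y$. Put
$$F_x(\beta)=\chi(\eta_x/V)\sqrt{q(\eta)/\nu^{\Lambda\setminus x}(\beta)},$$
which is zero if $\eta_x<0$. For $y\neq x$ and $\eta_x\geq1$,
$$\sqrt{\nu^{\Lambda\setminus x}(\beta)}\,F_x(\beta+\delta_y)=\chi\big((\eta_x-1)/V\big)\sqrt{a_y(\eta-\delta_x)} .$$
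Also, $a_x(\eta-\delta_x)=g(\eta_x)q(\eta)$, and $g(\eta_x)=1+O(1/V)$ when $\eta_x\ge\gamma V/4$. Therefore
$$\nu^{\Lambda\setminus x}(\beta)\big(F_x(\beta+\delta_y)-F_x(\beta)\big)^2\le C\,1\{\eta_x\ge\tfrac{\gamma V}4\}\Big[\big(\operatorname{osc}_\Lambda\sqrt{a(\eta-\delta_x)}\big)^2+\frac{q(\eta)}{V^2}\Big].$$

Since $(f_j-f_0)^2\le j\sum_{i<j}(f_{i+1}-f_i)^2$ and $b>2$, every $f:\mathbb N_0\to\mathbb R$ satisfies
$$\operatorname{Var}_\nu f\le C\sum_i\nu(i)(1+i)^2(f_{i+1}-f_i)^2.$$
Tensorize this by the Efron–Stein inequality [BLM, Ch. 3]. At most $C$ sites hold $\gamma V/4-1$ or more particles, and $\sum_y(1+\eta_y)^2\le CV^2$. With (24), we get
$$\sum_x\operatorname{Var}_{\nu^{\Lambda\setminus x}}F_x\le\frac C\lambda+\frac C{V^2}\,E\sum_x1\{\eta_x\ge\tfrac{\gamma V}4\}\sum_{y\ne x}(1+\eta_y)^2 .$$
The random sum is always $O(V^2)$. By Step 3 it is $O(KV)$ with probability tending to one. So the right side tends to $0$.

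Put $\alpha_x=\|F_x\|_2^2$, with norms now taken with respect to $\nu^{\Lambda\setminus x}$. The measure $\sum_xF_x^2\,\nu^{N,x}$ equals $q(\eta)\sum_x\chi(\eta_x/V)^2$. By Step 3, it is within $o(1)$ of $q$ in total variation. In particular, $\sum_x\alpha_x\to1$. Finally, by Cauchy–Schwarz,
$$\sum_x\|F_x^2-\alpha_x\|_1\le2\sum_x\sqrt{\alpha_x}\,\|F_x-\sqrt{\alpha_x}\|_2\le C\Big(\sum_x\operatorname{Var}F_x\Big)^{1/2}\to0 .$$
Normalizing $\alpha$ gives the claim. All estimates are uniform in the initial law and in $\tau$. ∎
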